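\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}

\newcommand{\D}{\mathbf{D}}
\newcommand{\DA}{\mathbf{DA}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cLog}{\mathcal{L}og}
\newcommand{\Log}[1]{\mathcal{L}og^{(#1)}}
\newcommand{\hLog}{\widehat{\mathcal{L}og}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\isom}{\cong}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{ex}[defn]{Example}
\newtheorem{rem}[defn]{Remark}
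\theoremstyle{plain}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}
\title{Polylogarithm for families of smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the motivic logarithm and polylogarithm of an arbitrary smooth scheme with a section, with integral coefficients. For families of $K(\pi,1)$-spaces they realize to the sheaf theoretic objects. In particular, the polylogarithm of a curve of any positive genus is motivic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about the conjectures of Beilinson and Bloch--Kato rests on the cyclotomic polylogarithm \cite{De}, the elliptic polylogarithm \cite{BL}, and the fact that both are motivic. The two come from one topological observation: on a $K(\pi,1)$-space, the local system given by the group ring has the homology of a point.

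This observation does not involve a group law. As reported in \cite{HK}, Beilinson and Levin expected a polylogarithm on every $K(\pi,1)$. They defined the sheaf theoretic one on projective curves (see \cite{Ki09}), and Wildeshaus \cite{Wi} developed the theory for mixed Shimura varieties. Motivic constructions have been confined to commutative groups. They exist for $\Gm$ \cite{HW}, for elliptic curves \cite{BL}, for abelian schemes \cite{Ki99}, and, by the work of Huber and Kings \cite{HK}, for smooth commutative group schemes with connected fibres. In \cite{HK} the group law is used twice. The logarithm is a symmetric power of the Kummer extension, and the eigenspaces of multiplication by an integer stand in for the missing motivic $t$-structure. A curve of genus two offers neither.

In this paper we carry out the program of Beilinson and Levin in the motivic setting, for all smooth schemes with a section. Let $S$ be noetherian of finite dimension, let $\pi:X\to S$ be smooth of relative dimension $d$, and let $x$ be a section with open complement $j:U\to X$. We work in the stable motivic homotopy category $\SH$. Put $\omega=\pi^!\one$. In motives and in sheaves this object is $\one(d)[2d]$.

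A group ring has many completions. We select one by a dualizable object $T$ on $X$ which contains $\one$ as a direct summand. An object is \emph{$T$-unipotent} if it is built from objects $T\otimes\pi^*N$. The choice $T=\one$ gives the unipotent completion, and other choices give relative completions.

\begin{thmA}
There is a $T$-unipotent pro-object $\cLog$ on $X$ with a morphism $\one\to x^*\cLog$, such that the following hold.
\begin{enumerate}
\item $\cLog$ pro-represents the functor $F\mapsto\Hom(\one,x^*F)$ on $T$-unipotent objects, and $\pi_!(\cLog\otimes\omega)\isom\one$.
\item Let $I$ be the kernel of the augmentation $x^*\cLog\to\one$. There is a unique morphism
\[ \pol:I\to\pi_!j_*j^*(\cLog\otimes\omega)[-1] \]
whose residue is the inclusion of $I$.
\item $\cLog$ and $\pol$ are functorial in $(X,x,T)$. They commute with arbitrary base change and with realizations.
\item Suppose that the realization of $T$ defines a logarithm sheaf on $X$, whose fibres are completed group rings. It is the realization of $\cLog$ if and only if the fibres of $\pi$ are $K(\pi,1)$-spaces relative to $T$. In that case $\pol$ realizes to the sheaf theoretic polylogarithm.
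\end{enumerate}
\end{thmA}

The precise statements are Theorems \ref{thm:univ}, \ref{thm:funct}, \ref{thm:sheaf} and \ref{thm:pol}. Over a field there is also a profinite version. It lifts the polylogarithm of any \'etale $K(\pi,1)$ with coefficients in the full Iwasawa algebra (Theorem \ref{thm:profinite}).

Part (4) is a statement about pro-objects. The individual terms of our tower are complexes, and normally one would need a motivic $t$-structure to truncate them. For projective curves we can do without it.

\begin{thmB}
Let $X$ be a smooth projective curve of genus $g\geq1$ over a regular base, and let $T=\one$. With rational coefficients, $\cLog$ is isomorphic to a tower of motives $L_n$ which realize to lisse sheaves. The stalk of $L_n$ at $y$ is the path module $\Q[\pi_1(X_s;x,y)]$ modulo the $(n+1)$-st power of the augmentation ideal. Up to a shift, the $n$-th graded piece of the tower is the pull-back of a direct summand of the motive of $X^n$.
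\end{thmB}

For a commutative group scheme we recover the logarithm and the polylogarithm of \cite{HK}. The comparison also shows that the vanishing theorem and the universal property of loc.\ cit.\ need no hypothesis on the characteristic.

The proofs are short, for the following reason. The logarithm sheaf is a tower of universal extensions, in which each step kills the first homology of the previous one. Isolating the first homology requires a $t$-structure. We kill the \emph{whole} reduced homology instead. This is possible in any triangulated category with six operations, and it makes the vanishing theorem hold by construction. The $K(\pi,1)$-property is needed only afterwards, to recognize the realization.

We should say what is not done here. We prove no new formula for special values of $L$-functions. On a hyperbolic curve the stalks of $\cLog$ do not split in general, so the values of the polylogarithm are extensions between mixed motives. We also do not prove the analogue of Theorem B for varieties of arbitrary dimension.

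\subsection*{Organization of the paper}
Section \ref{sec:setting} collects the conventions. The motivic logarithm is constructed in Section \ref{sec:log} and compared with the logarithm sheaf in Section \ref{sec:sheaf}. Section \ref{sec:pol} treats the polylogarithm, and Section \ref{sec:comp} relates it to earlier definitions. The computations for curves and for group schemes are postponed to Section \ref{sec:proofs}. Two lemmas on triangulated categories are in the appendix.

\subsection*{Acknowledgements}
The definition of the polylogarithm by its residue is due to Beilinson, Deligne and Levin. The use of compact supports is an idea of Huber and Kings. Towers of universal extensions are standard in abelian categories, see for example \cite{AIK}. Our tower is a form of the cobar construction. Its relatives are the cosimplicial path spaces of Wojtkowiak and Beilinson, whose motives are studied in \cite{DG}, \cite{DS} and \cite{TD}. Theorem B is a motivic form of a theorem of Labute \cite{La}, and its proof uses the projectors of Jones and Wenzl \cite{We}.

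\section{Setting and preliminaries}\label{sec:setting}

\subsection{Geometric situation}
The base $S$ is noetherian of finite dimension. The morphism $\pi:X\to S$ is smooth, separated and of finite type, of relative dimension $d\geq 1$. We fix a section $x:S\to X$.

Let $\iota:D\to X$ be a closed subscheme which contains $x(S)$ and whose structure map $\pi_D$ is smooth. Its open complement is $j:U\to X$. The main case is $D=x(S)$.

\subsection{Motivic setting}
Here $\D(X)$ is one of the following: the category $\SH(X)$, the category of modules over Spitzweck's motivic cohomology spectrum, or the category $\DA(X)$ of \'etale motives with rational coefficients. We use only the tensor triangulated structure and the six operations \cite{Ay07}, \cite{CD19}.

\subsection{Sheaf theoretic setting}
Here $\D(X)$ is the derived category of analytic sheaves or of mixed Hodge modules, with coefficients $\Lambda=\Q$, or of $\ell$-adic sheaves, with $\Lambda=\Q_\ell$. The hypotheses on $S$ are those of \cite[Section 2]{HK}, and we use the constructible $t$-structure. We also allow the derived category of \'etale sheaves of modules over $\Lambda=\Z/\ell^r$, with $\ell$ invertible on $S$.

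\subsection{Notation}
All functors are the triangulated ones, and $\one$ is the unit object. The object $\omega=\pi^!\one$ is invertible and $\pi^!N=\pi^*N\otimes\omega$. Hence
\[ \pi_\#=\pi_!(-\otimes\omega) \]
is left adjoint to $\pi^*$. It satisfies the projection formula. Except in $\SH$ we have $\omega=\one(d)[2d]$.

We write $M=\pi_\#\one$ for the motive of $X$ and $\Delta:M\to M\otimes M$ for its diagonal. The unit $\one\to\pi^*M$ is induced by the diagonal section of $X\times_SX$. Therefore, if $\gamma:\pi^*N\to\pi^*N'$ is adjoint to $\mu:M\otimes N\to N'$, then
\begin{equation}\label{eq:diag}
\pi_\#(\gamma)=(\id_M\otimes\mu)\circ(\Delta\otimes\id_N).
\end{equation}

Pro-objects are formed in the triangulated categories themselves. For a pro-object $L=(L_i)$ and an object $N$ we have $\Hom(L,N)=\varinjlim\Hom(L_i,N)$. A morphism of pro-objects is invertible if it induces bijections on $\Hom(-,N)$ for all $N$ in a full subcategory containing the terms of both. Categories of pro-objects have cofiltered limits, so their idempotents split.

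\subsection{Realizations}
By a \emph{realization} we mean a family of exact tensor functors between two settings which commutes with $f^*$ and $f_!$, and with $f^!$ for smooth $f$. It is enough to have it on constructible objects. The changes of coefficients between the motivic settings are examples. So are the Betti realization \cite{Ay10}, the \'etale realizations \cite{Ay14}, \cite{CD16}, and the Hodge realization \cite{Tu}. Pull-back along any morphism of bases $S'\to S$ has the same properties.

\subsection{Unipotent and tame objects}
Fix a constructible dualizable object $T\in\D(X)$ together with a decomposition $T=\one\oplus T'$.

\begin{defn}
Let $\cU_T$ be the thick subcategory of $\D(X)$ generated by the objects $T\otimes\pi^*N$ with $N\in\D(S)$. Its objects are called \emph{$T$-unipotent}, or \emph{unipotent} if $T=\one$. An object is \emph{tame} if it lies in the thick subcategory generated by the objects $P\otimes\pi^*N$ with $P$ dualizable.
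\end{defn}

\begin{lemma}\label{lem:purity}
Let $F$ be tame.
\begin{enumerate}
\item The natural map $\iota^*F\otimes\pi_D^!\one\to\iota^!(F\otimes\omega)$ is an isomorphism.
\item On $F\otimes\omega$, the functors $\iota^!$ and $j_*j^*$ commute with base change and realizations.
\end{enumerate}
\end{lemma}
\begin{proof}
Each assertion says that a natural transformation of exact functors is invertible on $F$. So we may assume $F=P\otimes\pi^*N$ with $P$ dualizable. A dualizable factor can be moved out of $\iota^!$, whence
\[ \iota^!(F\otimes\omega)=\iota^*P\otimes\iota^!\pi^!N=\iota^*P\otimes\pi_D^!N. \]
As $\pi$ and $\pi_D$ are smooth, this gives (1) and the assertion on $\iota^!$ in (2). The assertion on $j_*j^*$ follows from the localization triangle.
\end{proof}

\section{The motivic logarithm}\label{sec:log}
Up to Section \ref{sec:curves} the arguments are valid in every setting.

\subsection{Definition of the logarithm}
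Consider the functors and the object
\[ \Gamma(F)=\pi_\#(T^\vee\otimes F),\qquad E(N)=T\otimes\pi^*N,\qquad V=x^*T^\vee. \]
Then $\Gamma$ is left adjoint to $E$. For $T=\one$ they are $\pi_\#$, $\pi^*$ and $\one$.

\begin{defn}
A \emph{marking} of an object or pro-object $F$ on $X$ is a morphism $u:\one\to x^*F$. A morphism is \emph{marked} if it respects the markings.
\end{defn}

By duality, markings of $E(N)$ are the same as morphisms $V\to N$. Let $(F,u)$ be marked. The image of $u$ under the unit $F\to E\Gamma F$ is thus a morphism
\[ s_u:V\to\Gamma F. \]
It is natural for marked morphisms. By construction:
\begin{equation}\label{eq:marking}
\text{if $\varphi:F\to E(N)$ is adjoint to $q:\Gamma F\to N$, then $\varphi$ sends $u$ to $q\circ s_u$.}
\end{equation}
When $T$ is replaced by $\one$ we write $\sigma_u:\one\to\pi_\#F$ for $s_u$.

Put $A=\pi_\#(T^\vee\otimes T)$. Then $\Gamma E(N)=A\otimes N$, and the counit of the adjunction is $e\otimes\id_N$ for a morphism $e:A\to\one$. On the summand $M$ of $A$ this is the structure map, which is split by $x$. We define $\sH\in\D(S)$ by
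\[ A=\one\oplus\sH[1],\qquad\sH[1]=\ker(e). \]
For $T=\one$, the object $\sH[1]$ is the reduced motive of $X$.

\begin{prop}\label{prop:tower}
There is a tower of marked $T$-unipotent objects $(\Log{n},u_n)$, $n\geq 0$, with the following properties.
\begin{enumerate}
\item $\Log{0}=E(V)$, and for $n\geq1$ there are exact triangles
\[ E(\sH^{\otimes n}\otimes V)\to\Log{n}\to\Log{n-1}. \]
\item $\Gamma\Log{n}=V\oplus Q_n$, where $V$ is embedded by $s_{u_n}$ and $Q_n\isom\sH^{\otimes(n+1)}\otimes V[1]$.
\item For $n\geq 1$ the transition map $\Gamma\Log{n}\to\Gamma\Log{n-1}$ vanishes on $Q_n$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $u_0$ correspond to $\id_V$. Applying \eqref{eq:marking} to the identity of $E(V)$ shows that $s_{u_0}$ is a section of $e\otimes\id_V$. This gives (2) for $n=0$.

Suppose that $\Log{n}$ is constructed. Let $q:\Gamma\Log{n}\to Q_n$ be the projection and $\beta:\Log{n}\to E(Q_n)$ its adjoint. Choose an exact triangle
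\[ E(Q_n)[-1]\to\Log{n+1}\to\Log{n}\xrightarrow{\beta}E(Q_n). \]
By \eqref{eq:marking}, $\beta$ sends $u_n$ to $q\circ s_{u_n}=0$. So $u_n$ lifts to a marking $u_{n+1}$. Applying $\Gamma$ we obtain
\[ A\otimes Q_n[-1]\to\Gamma\Log{n+1}\to V\oplus Q_n\xrightarrow{\Gamma\beta}A\otimes Q_n. \]
The summand $V$ lifts by $s_{u_{n+1}}$. Moreover $(e\otimes\id)\circ\Gamma\beta=q$, which is the identity on $Q_n$. Lemma \ref{lem:cancel} now shows that
\[ V\oplus(\sH\otimes Q_n)\to\Gamma\Log{n+1} \]
is an isomorphism. Let $Q_{n+1}$ be the second summand. It comes from the first term of the triangle, so the transition map vanishes on it.
\end{proof}

\begin{defn}
The \emph{logarithm} of $(X,x)$ relative to $T$ is the marked pro-object $(\cLog,u)=(\Log{n},u_n)_n$.
\end{defn}

The choices made in the construction do not affect this pro-object, as we show next.

\subsection{Vanishing of cohomology and universal property}

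\begin{lemma}\label{lem:criterion}
For a marked pro-object $(L,u)$ of $\cU_T$ the following are equivalent.
\begin{enumerate}
\item $s_u:V\to\Gamma L$ is an isomorphism.
\item For all $F\in\cU_T$ and $N\in\D(S)$, evaluation at $u$ is a bijection
\[ \Hom(L\otimes\pi^*N,F)\to\Hom(N,x^*F). \]
\end{enumerate}
Between two marked pro-objects with these properties there is a unique marked morphism, and it is invertible.
\end{lemma}
\begin{proof}
Both sides of (2) are cohomological functors of $F$. So (2) holds if and only if it holds for all $F=E(N')$. For such $F$, the projection formula and \eqref{eq:marking} identify the map with
\[ (s_u\otimes\id_N)^*:\Hom(\Gamma L\otimes N,N')\to\Hom(V\otimes N,N'). \]
This proves the equivalence. By passage to the limit, (2) extends to pro-objects $F$ and $N$. The last assertion is the case $N=\one$.
\end{proof}

The projection of $\Log{0}=T\otimes\pi^*x^*T^\vee$ onto its summand $\one$ defines a marked morphism $a:\cLog\to\one$, the \emph{augmentation}.

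\begin{theorem}[Universal property and vanishing]\label{thm:univ}
The pair $(\cLog,u)$ satisfies the conditions of Lemma \ref{lem:criterion}, and is thereby determined up to unique isomorphism. The adjoint of the augmentation is an isomorphism
\[ \varepsilon:\pi_\#\cLog=\pi_!(\cLog\otimes\omega)\to\one. \]
\end{theorem}
\begin{proof}
By Proposition \ref{prop:tower}, the tower $\Gamma\Log{n}$ is the sum of the constant tower $V$ and a tower with zero transition maps. So $s_u$ is an isomorphism.

The objects $\pi^*N$ lie in $\cU_T$, because $\one$ is a summand of $T$. For $F=\pi^*N$ the universal property says that $\sigma_u^*:\Hom(\pi_\#\cLog,N)\to\Hom(\one,N)$ is bijective. Hence $\sigma_u$ is an isomorphism. Since $a$ is marked, \eqref{eq:marking} gives $\varepsilon\circ\sigma_u=\id$.
\end{proof}

\begin{rem}
Let $T=\one$ and write $\cLog_x$ to indicate the base point. For a second section $y$, the pro-object $P_{y,x}=y^*\cLog_x$ is the motivic path module. By the universal property its identity extends uniquely to a morphism $\cLog_y\otimes\pi^*P_{y,x}\to\cLog_x$. This is the composition of paths.
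\end{rem}

\subsection{Functoriality and splitting principle}

\begin{theorem}[Functoriality]\label{thm:funct}
\begin{enumerate}
\item The pair $(\cLog,u)$ commutes with base change and with realizations.
\item Let $f:X_1\to X_2$ be an $S$-morphism with $f\circ x_1=x_2$ and $f^*T_2\in\cU_{T_1}$. Then there is a unique marked morphism
\[ f_\flat:\cLog_{X_1}\to f^*\cLog_{X_2}. \]
It is compatible with composition and with the augmentations.
\end{enumerate}
\end{theorem}
\begin{proof}
Base change and realizations commute with $E$, with $\Gamma$ and with their adjunction. So they preserve condition (1) of Lemma \ref{lem:criterion}. In (2), the terms of $f^*\cLog_{X_2}$ are $T_1$-unipotent, and all assertions follow from the universal property.
\end{proof}

\begin{cor}[Splitting principle]
Let $T_1=T_2=\one$, and suppose that $f$ induces an isomorphism of motives over $S$. Then $f_\flat$ is an isomorphism. In particular $t^*\cLog_{X_1}\isom x_2^*\cLog_{X_2}$ for every section $t$ with $f\circ t=x_2$.
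\end{cor}
\begin{proof}
The natural map $\pi_{1\#}f^*F\to\pi_{2\#}F$ is invertible for $F=\pi_2^*N$, hence for all unipotent $F$. It is compatible with the maps $\sigma_u$. So $f^*\cLog_{X_2}$ satisfies condition (1) of Lemma \ref{lem:criterion}.
\end{proof}

\subsection{The profinite logarithm}\label{sec:profinite}
Let $S=\Spec\,k$ for a field $k$, let $X$ be connected, and let $T=\one$. Consider the connected finite \'etale covers $f:Y\to X$ with a rational point $y$ above $x$. They form a cofiltered category. By Theorem \ref{thm:funct} and adjunction, the $f_!\cLog_Y$ form a projective system of pro-objects on $X$.

\begin{defn}
The \emph{profinite logarithm} is the pro-object
\[ \hLog=\varprojlim_{(Y,y)}f_!\cLog_Y. \]
It is marked by the maps $\one\to y^*\cLog_Y\to x^*f_!\cLog_Y$, and augmented by $\hLog\to\cLog_X\to\one$.
\end{defn}

The terms of $\hLog$ are tame, because $f_!\one$ is dualizable. Theorem \ref{thm:univ} for the covers $Y$ shows that the augmentation induces $\pi_\#\hLog\isom\one$.

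\subsection{Curves}\label{sec:curves}
Let $T=\one$. If the fibres of $\pi$ are connected affine curves, then $\sH$ realizes to a sheaf, and so does each $\Log{n}$. For projective curves the second homology contributes to $\sH$, and this fails. The next theorem provides a smaller tower.

\begin{theorem}\label{thm:curves}
Let $S$ be regular and connected. Let $X$ be a smooth projective curve over $S$ with connected fibres of genus $g\geq1$. There are objects $G_n\in\DA(S)$ and a tower of marked objects $L_n\in\DA(X)$ with the following properties.
\begin{enumerate}
\item $G_n[n]$ is a direct summand of $M^{\otimes n}$.
\item $L_0=\one$, and there are exact triangles $\pi^*G_n\to L_n\to L_{n-1}$.
\item $\pi_\#L_n\isom\one\oplus G_{n+1}[1]\oplus G_n(1)[2]$. The first summand is given by the marking, and the transition maps vanish on the other two.
\item The marked pro-object $(L_n)$ is isomorphic to $\cLog$.
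\item The Betti, Hodge and $\ell$-adic realizations of $L_n$ are lisse sheaves. On each geometric fibre, the marking identifies them with the group algebra of the fundamental group modulo the $(n+1)$-st power of the augmentation ideal.
\end{enumerate}
\end{theorem}

In the $\ell$-adic case, the group algebra is understood in the continuous sense explained below. The proof is in Section \ref{sec:proof-curves}.

\section{The logarithm sheaf}\label{sec:sheaf}
We now work in a sheaf theoretic setting and assume that $\pi$ has connected fibres. By Theorem \ref{thm:funct}, the pro-object $\cLog$ of this setting is the realization of the motivic one whenever $T$ is motivic.

\subsection{Completed group algebras}
Assume that $T=\Lambda$, or that $\Lambda$ is $\Q$ or $\Q_\ell$ and $T$ is a lisse sheaf which is semisimple on the geometric fibres.

Let $s$ be a geometric point of $S$, and let $\Pi_s$ be the fundamental group of $(X_s,x)$. Let $J\subset\Lambda[\Pi_s]$ be the annihilator of the stalk $T_x$. We denote by $R_s^{(n)}$ the local system $\Lambda[\Pi_s]/J^{n+1}$ on $X_s$, marked by $1$. In the \'etale settings we take its largest quotient which is a continuous representation of finite type.

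The system $R_s=(R_s^{(n)})_n$ pro-represents the exact functor $F\mapsto F_x$ on local systems killed by a power of $J$. This category is closed under extensions. Hence
\begin{equation}\label{eq:low}
\Hom(R^{(n)}_s,T_s)=T_x,\qquad\varinjlim_n\Ext^1_{X_s}(R_s^{(n)},T_s)=0.
\end{equation}

\begin{defn}
The fibre $X_s$ is a \emph{$K(\pi,1)$ relative to $T$} if
\[ \varinjlim_n\Ext^i_{X_s}(R_s^{(n)},T_s)=0\qquad\text{for all }i\geq2. \]
A \emph{logarithm sheaf} is a tower $\sL=(\sL^{(n)})$ of marked $T$-unipotent lisse sheaves on $X$ whose geometric fibres are the towers $R_s$.
\end{defn}

For $T=\Lambda$ this is the usual notion of a rational, respectively pro-$\ell$, $K(\pi,1)$. Logarithm sheaves are classically constructed from the decomposition $\pi_1(X)=\Pi_s\rtimes\pi_1(S)$, or its analogue after completion. The first factor acts by multiplication and the second by conjugation. We refer to \cite{Wi} and \cite{Ki09}, and to \cite{HZ} and \cite{Ha} for the Hodge structures.

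\begin{ex}\label{ex:kpi1}
\begin{enumerate}
\item An affine curve has cohomological dimension one. So it is a $K(\pi,1)$ relative to every $T$.
\item A projective curve of positive genus is a $K(\pi,1)$ relative to $\Lambda$. For $\Z/\ell^r$ see \cite[Theorem 1.1.4]{Ki09}. For $\Q$ and $\Q_\ell$ this classical fact also follows from Theorem \ref{thm:curves} (3) and (5).
\item A torsor under a torus over a complex abelian variety is homotopy equivalent to a nilmanifold. It is a $K(\pi,1)$ relative to $\Q$ by Nomizu's theorem \cite{No}.
\end{enumerate}
\end{ex}

\subsection{Realization of the logarithm}

\begin{theorem}\label{thm:sheaf}
Let $\sL$ be a logarithm sheaf. The unique marked morphism $\cLog\to\sL$ is an isomorphism if and only if every geometric fibre of $\pi$ is a $K(\pi,1)$ relative to $T$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:criterion}, the morphism is invertible if and only if $s_u:V\to\Gamma\sL$ is. The complexes $K_n=\Gamma\sL^{(n)}$ have constructible cohomology in degrees $[-2d,0]$. By base change and Poincar\'e duality, the stalk of $H^{-i}K_n$ at $s$ is the $\Lambda$-dual of $\Ext^i_{X_s}(R_s^{(n)},T_s)$. This shows that the condition is necessary.

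Conversely, assume it. By \eqref{eq:low} the map $V\to H^0K_n$ is an isomorphism, so $K_n=V\oplus\tau_{<0}K_n$. Fix $i>0$ and $m$. For $n\geq m$ let $Z_n\subset S$ be the support of the image of $H^{-i}K_n\to H^{-i}K_m$. The $Z_n$ form a decreasing sequence of constructible sets. The stalks have finite length, so our assumption and \eqref{eq:low} imply that no geometric point lies in all $Z_n$.

It follows that some $Z_n$ is empty, by compactness of the constructible topology. In the complex settings we use instead that a decreasing sequence of non-empty constructible sets has a common $\C$-point, as $\C$ is uncountable. So all towers $(H^{-i}K_n)_n$ with $i>0$ are zero as pro-objects. By Lemma \ref{lem:ghost} the same holds for $(\tau_{<0}K_n)_n$.
\end{proof}

\subsection{\'Etale $K(\pi,1)$-spaces}
Let $X/k$ be as in Section \ref{sec:profinite}, let $\bar k$ be a separable closure, and let $\Lambda=\Z/\ell^r$. The pro-sheaf $(f_!\Lambda)_{(Y,y)}$ is the Iwasawa algebra $\Lambda[[\pi_1(X_{\bar k},x)]]$. We call $X$ an \emph{\'etale $K(\pi,1)$} if every cohomology class of positive degree of a finite locally constant $\Lambda$-module on $X_{\bar k}$ vanishes on some finite \'etale cover. Artin neighbourhoods in characteristic zero are examples. So are all affine $X$ in positive characteristic \cite{Ac}.

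\begin{theorem}\label{thm:profinite}
If $X$ is an \'etale $K(\pi,1)$, the augmentations of the $\cLog_Y$ induce an isomorphism
\[ \hLog\isom\Lambda[[\pi_1(X_{\bar k},x)]]. \]
\end{theorem}
\begin{proof}
The terms on both sides are bounded complexes with finite locally constant cohomology. Let $F$ be such a complex. We show that on both sides evaluation at the marking identifies $\Hom(-,F)$ with $\Hom(\Lambda,x^*F)$.

Every open subgroup of $\pi_1(X_{\bar k},x)$ contains an open subgroup which is normal in $\pi_1(X,x)$. So the $Y_{\bar k}$ are cofinal among the pointed connected covers of $X_{\bar k}$. For large $Y$ the cohomology sheaves of $f^*F$ therefore come from $k$, and $f^*F$ is unipotent. Theorem \ref{thm:univ} gives the claim for $\hLog$.

On the other side we have $\varinjlim_Y H^0(Y,f^*F)$. By assumption, the maps $R\Gamma(Y_{\bar k},f^*F)\to F_{\bar x}$ induce isomorphisms on cohomology in the limit. Galois cohomology commutes with filtered colimits, so the Hochschild--Serre spectral sequence gives the claim.
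\end{proof}

\section{The polylogarithm}\label{sec:pol}
We return to an arbitrary setting. The following notion allows us to treat all versions of the logarithm at once.

\subsection{Residue sequences}
\begin{defn}
An \emph{acyclic system} on $X$ is a marked pro-object $(L,u)$ with tame terms, together with a marked morphism $a:L\to\one$ whose adjoint $\varepsilon:\pi_\#L\to\one$ is an isomorphism.
\end{defn}

We have shown that $\cLog$ and $\hLog$ are acyclic systems. For any acyclic system put
\[ R_D=\pi_{D!}\iota^!(L\otimes\omega),\qquad P_D=\pi_!j_*j^*(L\otimes\omega)[-1]. \]
By Lemma \ref{lem:purity} we have $R_D\isom\pi_{D\#}\iota^*L$. For $D=x(S)$ this is $x^*L$. Localization gives a projective system of exact triangles
\begin{equation}\label{eq:loc}
P_D\xrightarrow{\res}R_D\to\pi_\#L\to P_D[1].
\end{equation}

Let $\varepsilon_D:R_D\to\one$ be the composite of the middle arrow with $\varepsilon$. The map
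\[ \one\xrightarrow{u}x^*L\isom x^!(L\otimes\omega)\to R_D \]
is a section of $\varepsilon_D$. Indeed, naturality with respect to $a$ reduces this to the object $\one$, where it follows from $\pi\circ x=\id$. Hence
\[ R_D=\one\oplus I_D,\qquad I_D=\ker(\varepsilon_D). \]

\begin{lemma}[Functoriality]\label{lem:res}
Let $f:X_1\to X_2$ be an $S$-morphism with $f(D_1)\subset D_2$. Let $L_1$ and $L_2$ be acyclic systems, and let $\varphi:L_1\to f^*L_2$ respect the augmentations. Then $\varphi$ induces a morphism $\varphi_*$ between the sequences \eqref{eq:loc}. It maps $I_{D_1}$ to $I_{D_2}$.
\end{lemma}
\begin{proof}
Put $K_i=L_i\otimes\omega_i$. As $\omega_1=f^!\omega_2$, the projection formula gives
\[ f_!K_1\to L_2\otimes f_!f^!\omega_2\to K_2. \]
After applying $\pi_{2!}$ this is compatible with the maps $\varepsilon$, because $\varphi$ respects the augmentations. The terms of $f_!\iota_{1!}\iota_1^!K_1$ are supported on $D_2$. So they have no non-zero maps to objects of the form $j_{2*}F$. By \cite[Proposition 1.1.9]{BBD}, the morphism extends uniquely to the localization triangles. Now apply $\pi_{2!}$.
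\end{proof}

\subsection{The main result}

\begin{theorem}[Polylog]\label{thm:pol}
Let $L$ be an acyclic system on $X$, for example $\cLog$ or $\hLog$.
\begin{enumerate}
\item There is a unique morphism
\[ \pol_D:I_D\to\pi_!j_*j^*(L\otimes\omega)[-1] \]
such that $\res\circ\pol_D$ is the inclusion of $I_D$ into $R_D$. It is an isomorphism.
\item In the situation of Lemma \ref{lem:res}, for example for $\varphi=f_\flat$, the following diagram commutes:
\[\begin{CD}
I_{D_1}@>\pol_{D_1}>>P_{D_1}\\
@V\varphi_*VV@VV\varphi_*V\\
I_{D_2}@>\pol_{D_2}>>P_{D_2}.
\end{CD}\]
\item The morphism $\pol_D$ is compatible with every base change $S'\to S$.
\item It is compatible with change of coefficients and with the Betti, Hodge and \'etale realizations.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply $\Hom(-,N)$ to the triangles \eqref{eq:loc} and pass to the colimit. Using the isomorphism $\varepsilon$ we obtain a long exact sequence
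\[ \cdots\to\Hom(\one,N)\xrightarrow{\varepsilon_D^*}\Hom(R_D,N)\xrightarrow{\res^*}\Hom(P_D,N)\to\Hom(\one,N[1])\to\cdots. \]
For every $N$ the map $\varepsilon_D^*$ is injective with cokernel $\Hom(I_D,N)$. Also $\varepsilon_D\circ\res=0$, so $\res$ factors through $I_D$. The sequence shows that the resulting map $P_D\to I_D$ is an isomorphism. Its inverse is the only morphism with the property in (1).

In particular $\res$ is a monomorphism. Both composites in (2) have residue $\varphi_*|_{I_{D_1}}$, so they agree.

By Lemma \ref{lem:purity}, base change and realizations preserve the sequence \eqref{eq:loc}. They also preserve $\varepsilon_D$ and its section. So (3) and (4) follow from uniqueness.
\end{proof}

We spell out the consequence for classes at finite level, in any setting other than $\SH$.

\begin{cor}\label{cor:classes}
Let $N\in\D(S)$. Let $\alpha$ be a compatible system of morphisms $N\to\pi_{D\#}\iota^*\Log{n}$ which is killed by the augmentation. Then there is a unique compatible system of classes
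\[ \pol_\alpha^{(n)}\in\Ext^{2d-1}_S\bigl(N,\pi_!j_*j^*\Log{n}(d)\bigr) \]
with residue $\alpha$.
\end{cor}
\begin{proof}
Compatible systems are the same as morphisms from $N$ to the corresponding pro-objects. Take $\pol_\alpha=\pol_D\circ\alpha$.
\end{proof}

\section{Comparison with other definitions}\label{sec:comp}

\subsection{Polylog with $\pi_*$}
Let $D=x(S)$ and $I=I_D$. Composing $\pol$ with $\pi_!\to\pi_*$ and using adjunction gives a class
\[ \overline{\pol}\in\Ext^{2d-1}_U\bigl(j^*\pi^*I,j^*\cLog(d)\bigr). \]
If $\pi$ is proper, it carries the same information as $\pol$. Its value at a section $y$ of $U$ lies in $\Ext_S^{2d-1}(I,y^*\cLog(d))$.

\begin{cor}\label{cor:BL}
Let $X/S$ be a smooth projective curve with connected fibres of positive genus, and let $T=\one$. The integral motivic class $\overline{\pol}$ realizes to the polylogarithm extension of Beilinson and Levin in every sheaf theoretic setting.
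\end{cor}
\begin{proof}
By Theorem \ref{thm:sheaf} and Example \ref{ex:kpi1}, $\cLog$ realizes to the logarithm sheaf, and so $I$ realizes to its augmentation ideal. The extension of Beilinson and Levin is defined as the class whose residue is the identity of this ideal \cite[Definition 1.2.3]{Ki09}. Now apply Theorem \ref{thm:pol}.
\end{proof}

\subsection{Commutative group schemes}\label{sec:groups}
Let $X$ be a smooth commutative group scheme with connected fibres, and let $x$ be its unit. We work in $\DA$ with $T=\one$. Let $H[1]$ be the motive defined by the \'etale sheaf $X\otimes\Q$, and let $b:M\to H[1]$ be the summation map. By \cite[Theorem 3.3]{AHP}, $b$ induces an isomorphism of Hopf objects
\begin{equation}\label{eq:AHP}
M\isom\bigoplus_i\Sym^i(H[1]),
\end{equation}
where almost all summands vanish.

The Kummer motive $\cK$ of \cite[Section 4]{HK} is defined by a complex of \'etale sheaves. It sits in a triangle
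\[ \pi^*H\to\cK\to\one\to\pi^*H[1] \]
whose last map is adjoint to $b$. The logarithm of Huber and Kings is the tower $\cK^{(n)}=\Sym^n\cK$ with its natural marking.

\begin{theorem}\label{thm:groups}
Over any base $S$, the marked pro-object $(\cK^{(n)})$ is isomorphic to $\cLog$.
\end{theorem}

The proof is in Section \ref{sec:proof-groups}. By Corollary \ref{cor:classes}, the classes of \cite{HK} are therefore our classes $\pol_\alpha$. For the unit section, $\alpha$ is the inclusion of $H$ into $I$. For an \'etale torsion subscheme $D$ containing the unit, $\alpha$ is a function of degree zero on $D$.

In \cite{HK}, the vanishing theorem and the universal property of $(\cK^{(n)})$ are proved in characteristic zero and for affine groups. That proof uses the equality of homological and numerical equivalence on abelian varieties. In positive characteristic this equality now follows from the results announced in \cite{Op}. Our argument does not need it.

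\subsection{Special cases}
\begin{enumerate}
\item For $\Gm$, elliptic curves and abelian schemes, Theorem \ref{thm:groups} and the comparison in \cite{HK} identify our classes with those of \cite{HW}, \cite{BL} and \cite{Ki99}. Another construction for $\Gm$ is given in \cite{DF}.
\item For projective curves of genus at least two, we know of no earlier motivic construction. Applied to the embedding of a curve into its Jacobian, Theorem \ref{thm:pol} (2) lifts the push-forward formula of \cite[Section 3.1]{Ki09} to motives.
\item Torsors under tori over abelian schemes occur as the fibres of mixed Shimura varieties. Their fundamental groups are in general not commutative. By Example \ref{ex:kpi1} (3), their logarithm sheaves \cite{Wi} and the associated polylogarithms are motivic.
\item Let $X$ be an open modular curve and $H$ the first homology motive of the universal elliptic curve. Take $T=\bigoplus_{k\leq m}\Sym^kH$. As $m$ grows, $x^*\cLog$ realizes to the dual of the coordinate ring of the relative completion \cite{Ha} of the modular group. Example \ref{ex:kpi1} (1) and Theorem \ref{thm:pol} give a motivic polylogarithm with these coefficients.
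\item In \cite{DG}, \cite{DS} and \cite{TD}, the classical path torsor is extracted from a motivic path space by a $t$-structure. Such a $t$-structure is available for mixed Tate motives over number fields. For projective curves of positive genus, the motives $y^*L_n$ of Theorem \ref{thm:curves} exist unconditionally.
\end{enumerate}

\section{Proofs for curves and group schemes}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:curves}}\label{sec:proof-curves}
Since $S$ is regular and connected, the comparison with $K$-theory \cite{CD19} gives $\Hom(\one,\one)=\Q$ and $\Hom(\one(1)[2],\one)=0$ in $\DA(S)$. Let $[X]:\one(1)[2]\to M$ be the fundamental class. Poincar\'e duality says that the copairing
\[ c=\Delta\circ[X]:\one(1)[2]\to M\otimes M \]
is perfect. Under this duality $[X]$ corresponds to the structure map $e:M\to\one$, so it is a split monomorphism. As $e\circ[X]=0$, we can write
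\begin{equation}\label{eq:Mcurve}
M=M_0\oplus M_1\oplus M_2=\one\oplus H[1]\oplus\one(1)[2].
\end{equation}
Here $M_0$ is embedded by $x$, $M_2$ is embedded by $[X]$, and $M_1\oplus M_2=\ker(e)$. The realization of $H$ is the lisse sheaf of first homology groups.

Let $c_{ab}$ be the component of $c$ in $M_a\otimes M_b$. We have $(e\otimes\id)c=(\id\otimes e)c=[X]$. So $c_{00}$, $c_{01}$ and $c_{10}$ vanish, while $c_{02}$ and $c_{20}$ are the identity. Thus the matrix of $c$ is triangular with respect to the antidiagonal, and $c_{11}$ is perfect. We regard it as a morphism
\[ \theta:\one(1)\to H\otimes H. \]
Let $v:H\otimes H\to\one(1)$ be the inverse pairing. Suppressing Tate twists, we have
\begin{equation}\label{eq:zigzag}
(v\otimes\id)(\id\otimes\theta)=\id_H=(\id\otimes v)(\theta\otimes\id).
\end{equation}
The rational number $\delta=v\circ\theta$ can be computed in a realization at a geometric point. There $\theta$ is a non-degenerate alternating tensor on a space of dimension $2g$, so $\delta=-2g$.

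\begin{lemma}\label{lem:wenzl}
There are objects $G_n$ with $G_0=\one$ and $G_1=H$, and morphisms $p_n:H\otimes G_n\to G_{n+1}$ with $p_0=\id$, such that for $n\geq1$ the sequence
\[ 0\to G_{n-1}(1)\xrightarrow{\kappa_n}H\otimes G_n\xrightarrow{p_n}G_{n+1}\to0,\qquad\kappa_n=(\id\otimes p_{n-1})(\theta\otimes\id), \]
is split exact.
\end{lemma}
\begin{proof}
This is Wenzl's recursion. We suppress Tate twists, and construct sections $t_n$ of $p_n$ as well, starting with $t_0=\id$. Put $\delta_1=\delta$ and $\delta_{n+1}=\delta-\delta_n^{-1}$. Since $\delta\leq-2$, induction gives $\delta_n\leq-1$ for all $n$.

Given $p_{n-1}$ and $t_{n-1}$, let
\[ \lambda_n=(v\otimes\id)(\id\otimes t_{n-1}):H\otimes G_n\to G_{n-1}. \]
Suppose that $\lambda_n\kappa_n=\delta_n$, which is clear for $n=1$. Then $\id-\delta_n^{-1}\kappa_n\lambda_n$ is an idempotent. Let $G_{n+1}$ be its image, with inclusion $t_n$ and projection $p_n$. This gives the split exact sequence.

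It remains to compute $\lambda_{n+1}\kappa_{n+1}$. By \eqref{eq:zigzag},
\[ (\id\otimes\lambda_n)(\theta\otimes\id)=t_{n-1},\qquad(v\otimes\id)(\id\otimes\kappa_n)=p_{n-1}. \]
Therefore
\[ \lambda_{n+1}\kappa_{n+1}=(v\otimes\id)(\id\otimes t_np_n)(\theta\otimes\id)=\delta-\delta_n^{-1}p_{n-1}t_{n-1}=\delta_{n+1}.\qedhere \]
\end{proof}

By the lemma, $G_n$ is a direct summand of $H^{\otimes n}$. This is assertion (1) of the theorem.

\begin{proof}[Proof of (2), (3) and (4)]
We construct $(L_n,u_n)$ together with a map $\pi^*G_n\to L_n$, starting from the identity of $L_0=\one$. Applying $\pi_\#$ to this map gives $i_n:M\otimes G_n\to\pi_\#L_n$. We carry two statements through the induction.
\begin{itemize}
\item[$(A_n)$] The map $\one\oplus G_{n+1}[1]\oplus G_n(1)[2]\to\pi_\#L_n$ is an isomorphism. Here the first summand is mapped by $\sigma_{u_n}$. The second is embedded into $M_1\otimes G_n$ by $t_n$, the third is $M_2\otimes G_n$, and both are then mapped by $i_n$.
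\item[$(B_n)$] Let $r_n:\pi_\#L_n\to G_{n+1}[1]$ be the resulting projection and $\mu_n=r_ni_n$. The restriction of $\mu_n$ to $M_1\otimes G_n$ is $p_n[1]$.
\end{itemize}
Note that $\mu_n$ vanishes on $M_2\otimes G_n$ by definition. For $n=0$ both statements follow from \eqref{eq:Mcurve}.

Assume them for $n$. Let $\beta$ be adjoint to $r_n$, and choose an exact triangle
\[ \pi^*G_{n+1}\to L_{n+1}\to L_n\xrightarrow{\beta}\pi^*G_{n+1}[1]. \]
Since $r_n\sigma_{u_n}=0$, the marking lifts to $L_{n+1}$ by \eqref{eq:marking}. We compute
\[ \partial=\pi_\#\beta:\pi_\#L_n\to M\otimes G_{n+1}[1]. \]
Its $M_0$-component is $r_n$. This is the identity on $G_{n+1}[1]$ and zero on $G_n(1)[2]$.

By \eqref{eq:diag} we have $\partial i_n=(\id\otimes\mu_n)(\Delta\otimes\id)$. So the restriction of $\partial$ to $G_n(1)[2]$ is $(\id\otimes\mu_n)(c\otimes\id)$. Consider its $M_1$-component. The term $c_{10}$ is zero, and the term $c_{12}$ is killed by $\mu_n$. By $(B_n)$, the term $c_{11}$ gives $\pm\kappa_{n+1}[2]$. Thus, on $G_{n+1}[1]\oplus G_n(1)[2]$, and with rows indexed by $M_0$, $M_1$, $M_2$,
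\begin{equation}\label{eq:matrix}
\partial=\begin{pmatrix}\id&0\\ *&\pm\kappa_{n+1}\\ *&*\end{pmatrix}.
\end{equation}

Using Lemma \ref{lem:wenzl}, write $M\otimes G_{n+1}=W_0\oplus W_1$ with
\begin{align*}
W_0&=t_{n+1}(G_{n+2})[1]\oplus(M_2\otimes G_{n+1}),\\
W_1&=(M_0\otimes G_{n+1})\oplus\kappa_{n+1}(G_n(1))[1].
\end{align*}
By \eqref{eq:matrix}, the induced map $G_{n+1}[1]\oplus G_n(1)[2]\to W_1[1]$ is triangular with invertible diagonal. Lemma \ref{lem:cancel} shows that $\one\oplus W_0\to\pi_\#L_{n+1}$ is an isomorphism. This is $(A_{n+1})$.

We have $i_{n+1}\circ\partial[-1]=0$, and $\mu_{n+1}$ kills $M_2\otimes G_{n+1}$. So the second column of \eqref{eq:matrix} shows that $\mu_{n+1}$ kills the image of $\kappa_{n+1}$. Also $\mu_{n+1}t_{n+1}=\id$ by definition. This proves $(B_{n+1})$.

The transition map vanishes on the image of $i_{n+1}$. This completes the proof of (2) and (3). By (3), the map $\sigma_u:\one\to(\pi_\#L_n)_n$ is an isomorphism of pro-objects. So (4) follows from Lemma \ref{lem:criterion}.
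\end{proof}

\begin{proof}[Proof of (5)]
The $G_n$ realize to lisse sheaves, and by (2) so do the $L_n$. We pass to a geometric fibre $X_s$ and use the notation of Section \ref{sec:sheaf}. The local system $L_n$ is killed by $J^{n+1}$. So the markings define compatible maps $R_s^{(n)}\to L_n$. For $n=0$ the map is an isomorphism.

Suppose that it is an isomorphism for $n-1$. Let $N$ be the kernel of $R_s^{(n)}\to R_s^{(n-1)}$, which is a constant local system. The connecting maps in homology for the two extensions of $L_{n-1}$ give
\[ H_1(X_s,L_{n-1})\to N\to G_n. \]
The first map is surjective, because $H_0(X_s,R_s^{(m)})=\Lambda$ for all $m$. The composite is induced by $r_{n-1}$, so it is bijective by $(A_{n-1})$. Hence $N\isom G_n$, and $R_s^{(n)}\isom L_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:groups}}\label{sec:proof-groups}
We use the notation of Section \ref{sec:groups} and put $S^n=\Sym^nH$. There are exact triangles
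\[ \pi^*S^{n+1}\to\cK^{(n+1)}\to\cK^{(n)}\xrightarrow{\beta_n}\pi^*S^{n+1}[1], \]
which come from short exact sequences of complexes of sheaves \cite[Section 4.3]{HK}. In particular the $\cK^{(n)}$ are unipotent.

Multiplication $\pi^*S^n\otimes\cK\to\cK^{(n+1)}$ maps the sequence $\pi^*S^n\otimes(\pi^*H\to\cK\to\one)$ to this sequence. On the left it is the multiplication $m:S^n\otimes H\to S^{n+1}$. On the right it is a non-zero rational multiple of the inclusion $\pi^*S^n\to\cK^{(n)}$. Let $i_n:M\otimes S^n\to\pi_\#\cK^{(n)}$ be induced by this inclusion. By \eqref{eq:diag}, the map $\pi_\#(\beta_n)\circ i_n$ is a non-zero rational multiple of
\[ d_n:M\otimes S^n\xrightarrow{\Delta}M\otimes M\otimes S^n\xrightarrow{b}M\otimes H[1]\otimes S^n\xrightarrow{m}M\otimes S^{n+1}[1]. \]

Under \eqref{eq:AHP} the $d_n$ are the Koszul differentials. Up to non-zero rational factors, the part of total degree $w$,
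\[ \Sym^w(H[1])\to\Sym^{w-1}(H[1])\otimes S^1[1]\to\cdots\to S^w[w], \]
is the $w$-th symmetric power of the two-term complex $\id:H[1]\to H[1]$. So it is contractible for $w>0$. As idempotents split in $\DA(S)$, we get decompositions
\[ M\otimes S^n=Z_n\oplus Z_n',\qquad Z_0=\one, \]
such that $d_n$ kills $Z_n$ and maps $Z_n'$ isomorphically onto $Z_{n+1}[1]$.

We claim that the marking and $i_n$ induce an isomorphism
\[ \one\oplus Z_n'\isom\pi_\#\cK^{(n)}. \]
This is clear for $n=0$. If it holds for $n$, apply Lemma \ref{lem:cancel} to the triangle
\[ Z'_{n+1}\oplus Z_{n+1}\xrightarrow{i_{n+1}}\pi_\#\cK^{(n+1)}\to\one\oplus Z_n'\to(Z'_{n+1}\oplus Z_{n+1})[1] \]
to obtain it for $n+1$. The same triangle shows that the transition map vanishes on $Z'_{n+1}$. Hence $\sigma_u:\one\to(\pi_\#\cK^{(n)})_n$ is an isomorphism, and Lemma \ref{lem:criterion} finishes the proof.\qed

\appendix
\section{Triangulated categories}

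\subsection{Cancellation in exact triangles}
\begin{lemma}\label{lem:cancel}
Let $W_0\oplus W_1\to B\to C_0\oplus C_1\xrightarrow{\partial}(W_0\oplus W_1)[1]$ be an exact triangle. Suppose that the inclusion of $C_0$ lifts to a map $C_0\to B$, and that the component $C_1\to W_1[1]$ of $\partial$ is an isomorphism. Then $C_0\oplus W_0\to B$ is an isomorphism.
\end{lemma}
\begin{proof}
Apply $\Hom(N,-)$. The map induced by $\partial$ has kernel $\Hom(N,C_0)$, and its image is a complement of $\Hom(N,W_0[1])$. So the long exact sequence reduces to short exact sequences
\[ 0\to\Hom(N,W_0)\to\Hom(N,B)\to\Hom(N,C_0)\to0, \]
which are split by the given lift.
\end{proof}

\subsection{Maps vanishing on cohomology}
\begin{lemma}\label{lem:ghost}
In a triangulated category with a $t$-structure, let $K_0\to K_1\to\cdots\to K_m$ be morphisms which vanish on cohomology. If all $K_i$ are concentrated in the same $m$ consecutive degrees, then the composite is zero.
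\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $b$ be the top degree. The composite $K_0\to K_1\to H^b(K_1)[-b]$ factors through the map on $H^b$, so it is zero. Hence $K_0\to K_1$ factors through $\tau_{<b}K_1$. The composite $\tau_{<b}K_1\to\tau_{<b}K_m$ vanishes by induction.
\end{proof}

\end{document}
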